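\documentclass[11pt]{amsart}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ep}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Localization for flat manifold bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

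\begin{abstract}
The diffeomorphism group of a closed oriented manifold has two classifying spaces, one for the smooth topology and one for the discrete topology. We prove that their rational cohomology rings agree after inverting any class which vanishes on the total space of the universal bundle. The proof treats each obstruction to flatness as the obstruction to finding a primitive of a cocycle, and shows that the universal extension which removes it is invisible after localization. It follows that the Euler and Pontryagin classes of flat odd-dimensional sphere bundles are algebraically independent. This completes the answer to a question of Haefliger; independence was previously known for $S^1$ and $S^3$. For spheres of dimension at least $9$, the result includes all of the infinitely many topological Pontryagin classes. We also show that every bundle with a fixed point free fiberwise torus action is rationally cobordant to a flat bundle. In particular, the rational cohomology of the mapping class group of a surface $\Sigma$ of genus at least two survives in the discrete diffeomorphism group of $\Sigma\times S^1$.
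\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the characteristic classes of flat fiber bundles. A bundle with closed fiber $M$ is flat if its structure group $\Diff(M)$ is replaced by $\Diff^\delta(M)$, the same group with the discrete topology. Geometrically, the total space is then foliated transversely to the fibers. The basic problem is to understand the map
\begin{equation}\label{eq:comparison}
H^*(B\Diff(M);\Q)\to H^*(B\Diff^\delta(M);\Q).
\end{equation}
Its kernel consists of obstructions to flatness, and its cokernel of secondary invariants. The target is unknown even when $M$ is a circle.

We show that \eqref{eq:comparison} becomes an isomorphism after a natural localization. The construction behind the proof resembles one in the theory of homotopy moment maps of Callies, Fr\'egier, Rogers and Zambon \cite{CFRZ}. There, a lifting problem for a Lie algebra acting on $M$ is reduced to finding a primitive of a single cocycle. When there is no primitive, one enlarges the Lie algebra by a complex of forms on $M$, in such a way that a primitive exists tautologically. We apply an analogous procedure repeatedly, with the base of a bundle in place of the Lie algebra, and we measure how much the cohomology changes at each step.

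To explain what the result says, we first recall the situation for Lie groups and for spheres.

\subsection{Lie groups}
For a compact Lie group, the analog of \eqref{eq:comparison} is zero in positive degrees, by Chern--Weil theory \cite{Milnor}. Similarly, a flat oriented vector bundle of rank $2n$ has trivial rational Pontryagin classes, and its Euler class squares to zero. So linear holonomy leaves almost nothing of the ring
\[
H^*(B\SO(2n);\Q)=\Q[e,p_1,\dots,p_{n-1}].
\]

\subsection{Sphere bundles}
Now allow the holonomy to be an arbitrary diffeomorphism of the unit sphere. Bott's theorem \cite{Bott} still forces Pontryagin polynomials of high degree to vanish, but only on the total space. For an even-dimensional sphere the cohomology of the base injects into that of the total space, so they vanish on the base too. For an odd-dimensional sphere this argument fails, because the Euler class dies on the total space.

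Morita \cite{Morita84} proved that all powers of $e$ are non-zero for flat circle bundles. Haefliger asked what happens for the higher odd-dimensional spheres (see \cite{Nariman23}). Nariman \cite{Nariman23} proved that every monomial in $e,p_1,\dots,p_{n-1}$ is non-zero in $H^*(B\Diff^\delta(S^{2n-1});\Q)$. This does not exclude relations between monomials. Prigge \cite{Prigge} proved that there are none for $S^3$. To our knowledge the question has remained open for all $S^{2n-1}$ with $n\geq3$.

Smooth sphere bundles have further classes, the topological Pontryagin classes $p_i$ for all $i\geq1$. Galatius and Randal-Williams \cite{GRW} showed that in high dimensions these are independent too. For the discrete group, their method gives independence in $H^*(-;\Z)\otimes\Q$. This does not decide the question in $H^*(-;\Q)$, since the homology of the discrete group is not finitely generated.

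\subsection{Summary of results}
We fix notation and recall the Mather--Thurston theorem in Sec.~\ref{sec:prelim}. Moment maps for families are introduced in Sec.~\ref{sec:moment}. One algebraic lemma is left to the appendix.

\subsubsection*{Localization}
Our main result is Thm.~\ref{thm:main}. For the universal bundle it says that if a class $a\in H^*(B\Diff(M);\Q)$ of even degree vanishes on the total space, then
\[
H^*(B\Diff(M);\Q)[a^{-1}]\xrightarrow{\ \cong\ }H^*(B\Diff^\delta(M);\Q)[a^{-1}].
\]
Thus a power of $a$ annihilates each obstruction to flatness, and turns each secondary class into a primary one. The theorem holds for every closed connected oriented $M$, and it has a version for a bundle over an arbitrary base.

\subsubsection*{Odd-dimensional spheres}
In Sec.~\ref{sec:spheres} we take $a=e$. We prove that $e,p_1,\dots,p_{n-1}$ are algebraically independent in $H^*(B\Diff^\delta(S^{2n-1});\Q)$ for every $n$. For $2n-1\geq9$, so are $e,p_1,p_2,\dots$ (Thm.~\ref{thm:spheres}). For $S^1$ and $S^3$ we compute the localized group cohomology completely.

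\subsubsection*{Torus actions}
Sec.~\ref{sec:torus} contains three further applications.
\begin{itemize}
\item A bundle over a closed oriented manifold is rationally cobordant to a flat bundle whenever a torus acts on it fiberwise without fixed points (Thm.~\ref{thm:torus}).
\item The rational cohomology of $\Mod(\Sigma_g)$, $g\geq 2$, injects into that of an index two subgroup of $\Diff^\delta(\Sigma_g\times S^1)$ (Cor.~\ref{cor:mcg}).
\item For a compact connected group acting non-trivially on $M$, flatness imposes no relation on its characteristic classes if and only if no isotropy group has full rank (Thm.~\ref{thm:compact}).
\end{itemize}
We compare our argument with earlier ones in Sec.~\ref{sec:other}, and list some questions in Sec.~\ref{sec:end}.

\section{Preliminaries}\label{sec:prelim}

Here we set up notation and state the results on foliations that we need.

\subsection{Conventions}
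Unless other coefficients are shown, cohomology is taken in a fixed field $\kk$ of characteristic zero, and $H^*=\bigoplus_kH^k$. Fibers and pullbacks are homotopy fibers and homotopy pullbacks. We identify a space with its singular complex when convenient.

Throughout, $M$ is a closed connected oriented smooth manifold of dimension $q\geq1$, and $\Diff(M)$ is its group of orientation-preserving diffeomorphisms with the $C^\infty$ topology. An \textbf{$M$-bundle} $\pi\colon E\to B$ is a bundle with structure group $\Diff(M)$. We put
\[
B^\flat=B\times_{B\Diff(M)}B\Diff^\delta(M).
\]
This is the universal space over $B$ on which the bundle becomes flat. For the universal bundle, $B^\flat=B\Diff^\delta(M)$.

Let $a\in H^{2d}(B)$. A map of graded $H^*(B)$-modules is an \textbf{$a$-equivalence} if it becomes an isomorphism after inverting $a$.

\subsection{Section spaces}
Let $\Delta/B$ be the category of simplices of $B$. Taking homotopy colimits identifies spaces over $B$ with those functors from $(\Delta/B)^{\mathrm{op}}$ to simplicial sets which send every morphism to a weak equivalence.

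For a simplex $\sigma$ of $B$, write $E_\sigma=\sigma^*E$. It is weakly equivalent to $M$. If $Y\to E$ is a fibration, then the sections of $Y$ over $E_\sigma$ form a functor of the above kind. We denote the corresponding space over $B$ by $\Sec_B(Y)$. A map $X\to\Sec_B(Y)$ over $B$ is the same as a section of $Y$ over $X\times_BE$. In particular, $Y$ has a tautological section over $\Sec_B(Y)\times_BE$.

\subsection{Foliations}
Let $B\Gamma_q$ be the classifying space for smooth transversely oriented Haefliger structures of codimension $q$. The normal bundle gives a map $\nu\colon B\Gamma_q\to B\SO(q)$, which we make into a fibration. Let $\tau\colon E\to B\SO(q)$ classify the vertical tangent bundle. The horizontal foliation of a flat bundle lifts $\tau$ through $\nu$. So there is a map over $B$
\begin{equation}\label{eq:MT}
B^\flat\to\Sec_B(\tau^*B\Gamma_q).
\end{equation}

\begin{thm}\label{thm:fol}
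\mbox{}
\begin{enumerate}
\item \textup{(Haefliger \cite{Haefliger})} The fiber of $\nu$ is $q$-connected.
\item \textup{(Mather, Thurston \cite{Mather,Thurston})} Over each point of $B$, the map \eqref{eq:MT} induces an isomorphism on the integral homology of the fibers.
\item \textup{(Bott \cite{Bott})} Homogeneous polynomials of degree $>2q$ in the rational Pontryagin classes of the normal bundle vanish on $B\Gamma_q$.
\end{enumerate}
\end{thm}

By (2) and the Serre spectral sequence, \eqref{eq:MT} induces an isomorphism of $H^*(B)$-algebras in cohomology. This parametrized form of the theorem is the one used in \cite{Nariman17,Nariman23}.

\subsection{Local systems}
A \textbf{local system} on $B$ is a functor from $(\Delta/B)^{\mathrm{op}}$ to chain complexes over $\kk$ which sends every morphism to a quasi-isomorphism. Local systems form the stable symmetric monoidal $\infty$-category of functors from $B$ to the derived category of $\kk$. Tensor products and exact triangles are computed pointwise. We write $\one$ for the unit, $[-,-]$ for morphisms in the homotopy category, and
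\[
H^k(L)=[L,\one[k]].
\]
Then $H^*(L)$ is a graded module over $H^*(\one)=H^*(B)$. We use the following standard facts.
\begin{itemize}
\item $H^*(L)$ is the cohomology of the homotopy colimit of $L$. Hence $H^k(L)=0$ if the values of $L$ have homology only in degrees $>k$.
\item If $C(X)$ denotes the fiberwise chains of a space $X$ over $B$, then $H^*(C(X))=H^*(X)$ as $H^*(B)$-modules.
\item The fiberwise cochains $\cA(\sigma)=C^*(E_\sigma;\kk)$ form a unital algebra, with $[\one,\cA[k]]=H^k(E)$. The unit $\one\to\cA$ induces $\pi^*$.
\end{itemize}

Regard $a\in H^{2d}(B)$ as a morphism $\one\to\one[2d]$. We say that $a$ \textbf{kills} $L$ if $a\otimes\id_L=0$.

\begin{lemma}\label{lem:kill}
If $a$ kills $L$, then it acts as zero on $H^*(L)$, and it kills every shift of $L$, every retract of $L$, and every tensor product $L\otimes L'$. If $\pi^*a=0$, then $a$ kills $\cA$.
\end{lemma}

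\begin{proof}
The action of $a$ on $H^*(L)$ is precomposition with $a\otimes\id_L$. The other properties hold because $a\otimes\id_L$ is natural in $L$ and compatible with shifts and tensor products. Finally, the unit axiom factors $a\otimes\id_\cA$ as
\[
\one\otimes\cA\xrightarrow{\ \pi^*a\,\otimes\,\id\ }\cA[2d]\otimes\cA\longrightarrow\cA[2d],
\]
where the second map is the product.
\end{proof}

\section{Moment maps for families}\label{sec:moment}

In this section we give a construction for bundles which resembles one of \cite{CFRZ} for Lie algebra actions.

\subsection{The infinitesimal picture}
Let a Lie algebra $\g$ act on $M$ preserving a closed form $\omega$. Contracting $\omega$ repeatedly with the generating vector fields gives a cocycle in $\Lambda\g^\vee\otimes\Omega(M)$. Up to signs, a homotopy moment map is a primitive of this cocycle \cite[Prop.~6.1]{CFRZ}. The same contractions define a map from the Hamiltonian vector fields to a shifted, truncated de Rham complex. Its homotopy fiber is the $L_\infty$-algebra of observables \cite{FRS}, \cite[Rem.~6.2]{CFRZ}. So the observables are the universal extension on which a primitive exists, and the kernel of the extension is abelian and made of forms on $M$.

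The algebras $\Lambda\g^\vee$ and $\Lambda\g^\vee\otimes\Omega(M)$ play the roles of the cochains on the base and on the total space of an $M$-bundle. The terminology of the following definition reflects this analogy.

\subsection{The universal extension}
Let $A$ be an abelian group. We use the standard model of the path fibration over $K(A,j+1)$, in which a map from a simplicial set $X$ to $K(A,j+1)$ is a normalized $(j+1)$-cocycle on $X$, and a lift is a primitive of that cocycle \cite[\S\S23--24]{May}.

\begin{defi}
Let $\pi\colon E\to B$ be an $M$-bundle and let $o\in Z^{j+1}(E;A)$ be a cocycle. A \textbf{moment map} for $o$ is a cochain $\mu\in C^j(E;A)$ with $\delta\mu=o$. The \textbf{universal extension} of $B$ defined by $o$ is
\[
B_o=\Sec_B(Y_o)\longrightarrow B,
\]
where $Y_o\to E$ is the pullback of the path fibration along $o$.
\end{defi}

Thus $B_o\to B$ has a section if and only if $o$ has a moment map, and the pullback of $o$ to $B_o\times_BE$ has a tautological one. The space $B_o$ is our analog of the observables.

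Explicitly, $B_o$ corresponds to the functor $P$ below. The functor $G$ is the analog of the abelian kernel:
\begin{align*}
P(\sigma)_k&=\{\mu\in C^j(E_\sigma\times\Delta^k;A)\mid\delta\mu=o\},\\
G(\sigma)_k&=\{\mu\in C^j(E_\sigma\times\Delta^k;A)\mid\delta\mu=0\}.
\end{align*}
Here $o$ is pulled back along $E_\sigma\times\Delta^k\to E$. We regard a simplicial vector space as a chain complex by normalization.

\begin{lemma}\label{lem:torsor}
Suppose that $j>q$. Then $G(\sigma)$ is a connected simplicial abelian group, $P(\sigma)$ is a $G(\sigma)$-torsor, and there is an equivalence of local systems
\[
G\otimes\kk\simeq\cA[j]\otimes(A\otimes\kk).
\]
\end{lemma}

\begin{proof}
Since $E_\sigma\times\Delta^k\simeq M$ has no cohomology above degree $q$, the set $P(\sigma)_k$ is non-empty. The group $G(\sigma)_k$ acts freely and transitively on it by addition.

Now $G(\sigma)$ is the mapping space from $E_\sigma$ to $K(A,j)$. By the Dold--Kan correspondence and the Eilenberg--Zilber theorem, its normalized complex is naturally quasi-isomorphic to the non-negative truncation of $C^*(E_\sigma;A)[j]$. The homology of the untruncated complex lies in degrees $j-q,\dots,j$, which are all positive. So the truncation changes nothing, and $G(\sigma)$ is connected.

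Finally, $E_\sigma$ has the homotopy type of a finite complex. Hence the natural maps
\[
C^*(E_\sigma;A)\otimes\kk\longleftarrow C^*(E_\sigma;\Z)\otimes A\otimes\kk\longrightarrow C^*(E_\sigma;\kk)\otimes_\kk(A\otimes\kk)
\]
are quasi-isomorphisms.
\end{proof}

The chains of a torsor carry a filtration which does not depend on a base point. This is important for us, because $B_o\to B$ need not have a section. The next lemma is proven in Appendix~\ref{app}.

\begin{lemma}\label{lem:filt}
Let $G$ be a connected simplicial abelian group and $P$ a $G$-torsor. Let $I\subset\kk[G]$ be the augmentation ideal, and put $F^m=I^m\kk[P]$, degree by degree. Then:
\begin{enumerate}
\item $F^m/F^{m+1}\cong\Sym^m(G\otimes\kk)$, naturally in the pair $(G,P)$;
\item $F^m$ has homology only in degrees $\geq m$.
\end{enumerate}
\end{lemma}

\section{The localization theorem}\label{sec:loc}

Throughout this section, $\pi\colon E\to B$ is an $M$-bundle and $a\in H^{2d}(B)$ satisfies $\pi^*a=0$. We first treat one universal extension, and then a tower of them.

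\begin{prop}\label{prop:step}
If $o\in Z^{j+1}(E;A)$ and $j>q$, then $H^*(B)\to H^*(B_o)$ is an $a$-equivalence.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:filt} to each pair $(G(\sigma),P(\sigma))$. We obtain a filtration
\[
C(B_o)=F^0\supset F^1\supset F^2\supset\cdots,\qquad F^m/F^{m+1}\cong\Sym^m(G\otimes\kk).
\]
The functor $\Sym^m(G\otimes\kk)$ is a retract of $(G\otimes\kk)^{\otimes m}$, since $\kk$ has characteristic zero. In particular it is a local system, and by induction so is each $F^m$. Lemmas~\ref{lem:kill} and~\ref{lem:torsor} show that $a$ kills $G\otimes\kk$. Therefore
\begin{equation}\label{eq:killed}
a\cdot H^*(F^m/F^{m+1})=0\qquad\text{for all }m\geq1.
\end{equation}

The quotient map $F^0\to F^0/F^1=\one$ induces $H^*(B)\to H^*(B_o)$. By the long exact sequence, it suffices to show that each $x\in H^k(F^1)$ is annihilated by a power of $a$.

By Lemma~\ref{lem:filt}(2) we have $H^k(F^{k+1})=0$. Hence $x$ is the image of a class $y\in H^k(F^1/F^{k+1})$. The local system $F^1/F^{k+1}$ is an iterated extension of the $k$ quotients $F^m/F^{m+1}$ with $1\leq m\leq k$. By \eqref{eq:killed} and the long exact sequences, $a^k$ annihilates $H^*(F^1/F^{k+1})$ in all degrees. So $a^ky=0$, and hence $a^kx=0$.
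\end{proof}

\begin{thm}\label{thm:sections}
Let $Z\to V$ be a fibration with simply connected base and $q$-connected fiber, and let $\tau\colon E\to V$ be any map. Then $H^*(B)\to H^*(\Sec_B(\tau^*Z))$ is an $a$-equivalence.
\end{thm}

\begin{proof}
The base and the fiber are simply connected. So $Z\to V$ has a Moore--Postnikov tower of principal fibrations
\[
Z\to\cdots\to Z_{q+2}\to Z_{q+1}\to Z_q=V.
\]
Here $Z\to Z_j$ has $j$-connected fiber, and $Z_j\to Z_{j-1}$ is the pullback of the path fibration along a map $k_j\colon Z_{j-1}\to K(A_j,j+1)$. Put
\[
S=\Sec_B(\tau^*Z),\qquad S_j=\Sec_B(\tau^*Z_j),
\]
so that $S_q=B$.

Fix $j>q$, and consider the $M$-bundle $E'=S_{j-1}\times_BE\to S_{j-1}$. The tautological section gives a map $E'\to Z_{j-1}$. Composing with $k_j$, we get a cocycle $o_j\in Z^{j+1}(E';A_j)$. For any $X\to S_{j-1}$, a lift to $S_j$ is a lift of $X\times_BE\to Z_{j-1}$ to $Z_j$. This is the same as a moment map for the pullback of $o_j$. Thus
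\[
S_j\simeq(S_{j-1})_{o_j}\quad\text{over }S_{j-1}.
\]
The pullback of $a$ to $S_{j-1}$ vanishes on $E'$, since $E'$ maps to $E$. So Prop.~\ref{prop:step} shows that $H^*(S_{j-1})\to H^*(S_j)$ is an $a$-equivalence. By induction, so is $H^*(B)\to H^*(S_j)$.

Each fiber of $S\to S_j$ is the space of sections of a fibration over $M$ with $j$-connected fiber. By obstruction theory it is $(j-q)$-connected. Hence $H^k(S_j)\to H^k(S)$ is an isomorphism for $k\leq j-q$, and
\[
H^*(S)=\varinjlim_jH^*(S_j).
\]
The theorem follows, because inverting $a$ commutes with direct limits.
\end{proof}

Note that no finiteness assumption was made on $B$ or on the groups $A_j$. We can now prove the main result.

\begin{thm}\label{thm:main}
Let $\pi\colon E\to B$ be an $M$-bundle, and let $a\in H^{2d}(B)$ satisfy $\pi^*a=0$. Then
\[
H^*(B)[a^{-1}]\longrightarrow H^*(B^\flat)[a^{-1}]
\]
is an isomorphism. In particular, if $a$ is not a zero divisor, then $H^*(B)\to H^*(B^\flat)$ is injective.
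\end{thm}

\begin{proof}
The space $B\SO(q)$ is simply connected. By Thm.~\ref{thm:fol}(1), we may apply Thm.~\ref{thm:sections} to $\nu\colon B\Gamma_q\to B\SO(q)$. By Thm.~\ref{thm:fol}(2), we have $H^*(\Sec_B(\tau^*B\Gamma_q))\cong H^*(B^\flat)$ as $H^*(B)$-algebras. For the last claim, note that $H^*(B)$ embeds in $H^*(B)[a^{-1}]$ when $a$ is not a zero divisor.
\end{proof}

\begin{remark}\label{rem:volume}
The theorem has no analog for volume-preserving diffeomorphisms. If the holonomy of a flat bundle preserves a volume form, then that form extends to a closed $q$-form on the total space, with non-zero fiber integral. So $\pi^*$ is injective, and every class $a$ as above becomes zero. The transverse volume has degree $q$, which is just outside the range $j>q$ of Prop.~\ref{prop:step}.
\end{remark}

\section{Odd-dimensional spheres}\label{sec:spheres}

Here we apply Thm.~\ref{thm:main} to the universal $S^{2n-1}$-bundle. Its fiberwise open cone is an oriented topological $\mathbb{R}^{2n}$-bundle. So it has an Euler class $e\in H^{2n}$ and rational Pontryagin classes $p_i\in H^{4i}$ for all $i\geq1$. On $B\SO(2n)$ these restrict to the usual classes. Hence $e,p_1,\dots,p_{n-1}$ are algebraically independent in $H^*(B\Diff(S^{2n-1}))$.

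In high dimensions we also use the following result, which relies on the finiteness theorem of Kupers \cite{Kupers}.

\begin{thm}[Galatius--Randal-Williams \cite{GRW}]\label{thm:GRW}
If $2n-1\geq9$, then $e^2,p_1,p_2,\dots$ are algebraically independent in $H^*(B\Diff(S^{2n-1});\Q)$.
\end{thm}

It does not matter here whether orientation-reversing diffeomorphisms are allowed, because a double cover is injective on rational cohomology. We may also replace $e^2$ by $e$: a relation $R(e,p)=0$ would give the relation $R(e,p)R(-e,p)=0$ among $e^2,p_1,p_2,\dots$.

\begin{thm}\label{thm:spheres}
For every $n\geq1$ the map
\[
H^*(B\Diff(S^{2n-1}))[e^{-1}]\longrightarrow H^*(B\Diff^\delta(S^{2n-1}))[e^{-1}]
\]
is an isomorphism. Moreover:
\begin{enumerate}
\item $\Q[e,p_1,\dots,p_{n-1}]\to H^*(B\Diff^\delta(S^{2n-1});\Q)$ is injective for every $n\geq1$;
\item $\Q[e,p_1,p_2,\dots]\to H^*(B\Diff^\delta(S^{2n-1});\Q)$ is injective for $2n-1\geq9$.
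\end{enumerate}
\end{thm}

\begin{proof}
The Gysin sequence gives $\pi^*e=0$, so the first claim is a case of Thm.~\ref{thm:main}. Now take $\kk=\Q$. Suppose that a polynomial $R$ in one of the two rings vanishes on $B\Diff^\delta(S^{2n-1})$. By the first claim, $e^rR=0$ in $H^*(B\Diff(S^{2n-1});\Q)$ for some $r$. The polynomial ring embeds in this cohomology ring, and it is a domain. Hence $R=0$.
\end{proof}

We have $\Diff(S^1)\simeq\SO(2)$ and, by Hatcher's theorem \cite{Hatcher}, $\Diff(S^3)\simeq\SO(4)$. In these cases the theorem is a complete calculation.

\begin{cor}\label{cor:S3}
There are isomorphisms of graded rings
\[
H^*(B\Diff^\delta(S^1))[e^{-1}]\cong\kk[e^{\pm1}],\qquad H^*(B\Diff^\delta(S^3))[e^{-1}]\cong\kk[e^{\pm1},p_1].
\]
\end{cor}

Thus every characteristic class of flat $S^3$-bundles becomes a polynomial in $e$ and $p_1$ after multiplication by a power of $e$.

\begin{remark}
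Thm.~\ref{thm:spheres} is consistent with Bott's theorem. Let $R$ be a Pontryagin polynomial of degree $>2(2n-1)$. It vanishes on the total space of a flat bundle. By the Gysin sequence, $R=e\,x$ for some class $x$ on the base. So Bott's theorem makes $R$ divisible by $e$, and the secondary class $x$ corresponds to the fraction $R/e$.
\end{remark}

\section{Torus actions}\label{sec:torus}

Borel's localization theorem is another source of classes that vanish on a total space. We use it in the following form (see \cite[\S3]{AB}). If a torus $T$ acts smoothly and without fixed points on a closed manifold $N$, then some non-zero homogeneous class $a\in H^*(BT)$ vanishes on $ET\times_TN$.

\subsection{Cobordism to flat bundles}
An $M$-bundle over a closed oriented manifold is \textbf{rationally cobordant to a flat bundle} if a disjoint union of some positive number of copies of it is cobordant, through $M$-bundles over oriented manifolds, to a flat one.

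\begin{lemma}\label{lem:bordism}
Suppose that an $M$-bundle over a space $X$ is such that $H^*(X)\to H^*(X^\flat)$ is injective. Then each of its pullbacks to a closed oriented manifold is rationally cobordant to a flat bundle.
\end{lemma}

\begin{proof}
The map $X^\flat\to X$ is surjective on rational homology. Rational oriented bordism is naturally isomorphic to homology with coefficients in $\Omega^{\SO}_*\otimes\Q$. So a positive multiple of each bordism class of $X$ comes from $X^\flat$.
\end{proof}

\begin{thm}\label{thm:torus}
Let $E\to B$ be a smooth $M$-bundle over a closed oriented manifold. Suppose that a torus $T$ acts smoothly on $E$, preserving each fiber and with no fixed points. Let $X=B\times BT$, with the $M$-bundle $ET\times_TE\to X$. Then $H^*(X)\to H^*(X^\flat)$ is injective, and $E\to B$ is rationally cobordant to a flat bundle.
\end{thm}

\begin{proof}
By Borel's theorem, some non-zero homogeneous $a\in H^*(BT)$ vanishes on $ET\times_TE$. It has even degree, and it is not a zero divisor in $H^*(X)=H^*(B)\otimes H^*(BT)$. So Thm.~\ref{thm:main} gives the injectivity. The bundle $E$ is the restriction to $B\times\{\mathrm{pt}\}$, so Lemma~\ref{lem:bordism} applies.
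\end{proof}

For example, every smooth oriented manifold bundle over a closed oriented manifold becomes rationally cobordant to a flat bundle once its fiber is multiplied by a circle.

\subsection{Mapping class groups}
Let $\Sigma_g$ be a closed oriented surface of genus $g\geq2$. Morita \cite{Morita87} showed that the classes $\kappa_i\in H^{2i}(\Mod(\Sigma_g);\Q)$ with $i\geq3$ vanish on $\Diff^\delta(\Sigma_g)$, although they are non-zero for large $g$. We show that a circle factor removes every obstruction of this kind.

The quotient of $\pi_1(\Sigma_g\times S^1)$ by its center is $\pi_1\Sigma_g$. This gives a homomorphism $\Diff(\Sigma_g\times S^1)\to\Out(\pi_1\Sigma_g)$. Let $\cD$ be the preimage of the index two subgroup $\Mod(\Sigma_g)$.

\begin{cor}\label{cor:mcg}
The map $H^*(B\Mod(\Sigma_g))\to H^*(B\cD^\delta)$ is injective.
\end{cor}

\begin{proof}
Let $x$ be a non-zero class. We have $B\Mod(\Sigma_g)\simeq B\Diff(\Sigma_g)$ by \cite{EE}, and every rational homology class has a multiple represented by a closed oriented manifold. So there is a smooth $\Sigma_g$-bundle $E\to B$ over such a manifold with $x|_B\neq0$.

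Apply Thm.~\ref{thm:torus} to $E\times S^1\to B$, with the circle rotating the second factor. The resulting bundle over $X=B\times BS^1$ has structure group $\Diff(\Sigma_g)\times S^1\subset\cD$. The class $x$ is non-zero on $X$, and hence on $X^\flat$. Since $\cD$ is an open subgroup, $X^\flat=X\times_{B\cD}B\cD^\delta$. So $X^\flat\to B\Mod(\Sigma_g)$ factors through $B\cD^\delta$, where $x$ must therefore be non-zero.
\end{proof}

\subsection{Compact structure groups}
For compact groups the condition on fixed points is also necessary.

\begin{thm}\label{thm:compact}
Let a compact connected Lie group $K$ act smoothly and non-trivially on $M$, and consider the $M$-bundle $EK\times_KM\to BK$. Then $H^*(BK)\to H^*((BK)^\flat)$ is injective if and only if no isotropy group has the same rank as $K$.
\end{thm}

\begin{proof}
Let $T$ be a maximal torus and $W$ the Weyl group. The rank condition says that $T$ has no fixed point. Recall that $H^*(BK)=H^*(BT)^W$.

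Suppose that $T$ has no fixed point. By Borel's theorem and Thm.~\ref{thm:main}, $H^*(BT)$ injects into $H^*((BT)^\flat)$. The injection $H^*(BK)\to H^*((BT)^\flat)$ factors through $H^*((BK)^\flat)$, which proves one direction.

Conversely, suppose that $T$ fixes a point. Since the conjugates of $T$ cover $K$, the action of $T$ is non-trivial. Since $M$ is connected, so is the isotropy representation at this point. Its first Pontryagin class $c\in H^4(BT)$ is a sum of squares of weights, so $c\neq0$.

The fixed point gives a section of the flat bundle over $(BT)^\flat$, along which the vertical tangent bundle has first Pontryagin class $c$. By Thm.~\ref{thm:fol}(3), $c^q$ vanishes on $(BT)^\flat$. Hence so does the non-zero class
\[
\prod_{w\in W}(w\cdot c)^q\in H^*(BK).
\]
Finally, $(BT)^\flat\to(BK)^\flat$ is a pullback of $BT\to BK$, so it is injective on cohomology by the Leray--Hirsch theorem. Thus this class already vanishes on $(BK)^\flat$.
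\end{proof}

\begin{ep}
Let $M=K/H$ with $H$ closed and connected. The rank condition is equivalent to $\chi(M)=0$. When it holds, Lemma~\ref{lem:bordism} shows that every $K/H$-bundle with structure group $K$ over a closed oriented manifold is rationally cobordant to a flat bundle. This applies to the sphere bundle of any oriented vector bundle of even rank. The holonomy of the flat bundle will in general be non-linear.
\end{ep}

\section{Relation to other work}\label{sec:other}

\subsection{Flat sphere bundles}
The idea of detecting classes of flat bundles by combining the parametrized Mather--Thurston theorem with torus actions is due to Nariman \cite{Nariman23}, who used free actions. Prigge's theorem for $S^3$ \cite{Prigge} builds on it. Thm.~\ref{thm:torus} only requires the absence of fixed points. Thm.~\ref{thm:main} requires no group action at all, and it controls the cokernel as well as the kernel. The absence of a group action is what allows us to reach the classes $p_i$ with $i>n$, which vanish on $B\SO(2n)$.

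Galatius and Randal-Williams \cite{GRW} detect those classes using finite cyclic groups of diffeomorphisms. Such groups have no rational homology in positive degrees, so they cannot detect classes in $H^*(B\Diff^\delta(S^{2n-1});\Q)$. Thm.~\ref{thm:spheres}(2) is the statement with rational coefficients.

\subsection{Loop spaces and section spaces}
For the universal circle bundle, Thm.~\ref{thm:sections} says that the $S^1$-equivariant cohomology of the free loop space of a simply connected space agrees with that of a point, after inverting the Euler class. This is a theorem of Goodwillie \cite{Goodwillie}, and it is the model for our result. Rational models of section spaces, built one Postnikov stage at a time, go back to Haefliger \cite{HaefligerSec}. Filtrations by powers of the augmentation ideal are classical; see Curtis \cite{Curtis} and Quillen \cite{Quillen}.

\subsection{Homotopy moment maps}
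Our construction resembles one in \cite{CFRZ}, namely the passage to a universal extension on which a moment map exists. We do not need any of the theorems proven there. The forms in \cite{CFRZ} have degree at most $\dim M$, whereas our cocycles have degree at least $\dim M+2$. This is why the kernel of our extension is connected, which Lemma~\ref{lem:filt} requires.

\section{Concluding remarks}\label{sec:end}

Our results leave several questions open.
\begin{itemize}
\item Thm.~\ref{thm:main} says nothing about classes annihilated by a power of $a$. In particular, it gives no information when $\chi(M)\neq0$, since $\pi^*$ is then injective. Is \eqref{eq:comparison} injective on the whole ring when $M$ is an odd-dimensional sphere?
\item The flat bundles of Sec.~\ref{sec:torus} are obtained from the Mather--Thurston theorem. Can one describe their holonomy explicitly?
\item The proof of Thm.~\ref{thm:main} uses only parts (1) and (2) of Thm.~\ref{thm:fol}. It therefore applies to any geometric structure for which these hold, provided that the space which replaces $B\SO(q)$ is simply connected. Remark~\ref{rem:volume} shows that the conclusion fails for volume forms. What happens for real analytic diffeomorphisms?
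\end{itemize}

\appendix
\section{Proof of Lemma \ref{lem:filt}}\label{app}

For a simplicial vector space we write $\pi_*$ for the homology of its normalized complex. We write group elements multiplicatively inside group rings.

\begin{proof}[Proof of (1)]
We work in one simplicial degree. For an abelian group $G$, consider the natural map
\begin{equation}\label{eq:gr}
\Sym^m(G\otimes\kk)\to I^m/I^{m+1},\qquad g_1\cdots g_m\mapsto(g_1-1)\cdots(g_m-1).
\end{equation}
Both sides commute with filtered colimits. So, to see that \eqref{eq:gr} is an isomorphism, we may assume that $G=\Z^r\times\Phi$ with $\Phi$ finite. In characteristic zero, $\kk[\Phi]$ is the product of $\kk$ and its augmentation ideal. Hence $\Phi$ affects neither side. For $G=\Z^r$ the claim is the description of the associated graded ring of $\kk[x_1^{\pm1},\dots,x_r^{\pm1}]$ at the point $(1,\dots,1)$.

A point of $P$ identifies $\kk[P]$ with $\kk[G]$, and $F^m$ with $I^m$. Changing the point changes the identification by multiplication with an element $g\in G$. Since $g-1\in I$, this is the identity on $I^m/I^{m+1}$. So the isomorphism $F^m/F^{m+1}\cong I^m/I^{m+1}$ is independent of the choice. It therefore commutes with the simplicial operators and with maps of pairs $(G,P)$.
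\end{proof}

\begin{proof}[Proof of (2)]
A vertex of $P$ identifies $P$ with $G$, so we may take $F^m=I^m$. Let $U=\pi_*(G)\otimes\kk$, which lies in degrees $\geq1$. The pointed map $G\to I$, $g\mapsto g-1$, induces the Hurewicz map $U\to\pi_*(I)$. By the Cartan--Serre theorem \cite[Appendix]{MM}, it extends to an isomorphism of algebras
\[
\Sym(U)\xrightarrow{\ \cong\ }\pi_*(\kk[G])=H_*(G;\kk),
\]
where $\Sym(U)$ is the free graded commutative algebra.

A product of $m$ elements of $\pi_*(I)$ defines an element of $\pi_*(I^m)$. By \eqref{eq:gr} and the K\"unneth theorem in characteristic zero, the composite
\begin{equation}\label{eq:split}
\Sym^m(U)\to\pi_*(I^m)\to\pi_*(I^m/I^{m+1})=\pi_*\bigl(\Sym^m(G\otimes\kk)\bigr)
\end{equation}
is an isomorphism. In particular the second map is surjective. So the long exact sequence breaks up into short exact sequences
\[
0\to\pi_*(I^{m+1})\to\pi_*(I^m)\to\pi_*(I^m/I^{m+1})\to0.
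\]
Thus each $\pi_*(I^m)$ is a subspace of $\Sym(U)$, and it contains $\Sym^{\geq m}(U)$.

We claim that equality holds. This is clear for $m=0$. If it holds for $m$, then $\pi_*(I^{m+1})$ is a subspace of $\Sym^{\geq m}(U)$ which contains $\Sym^{\geq m+1}(U)$. By \eqref{eq:split}, it meets $\Sym^m(U)$ only in zero. Hence it equals $\Sym^{\geq m+1}(U)$.

Since $U$ lies in degrees $\geq1$, we conclude that $\pi_*(I^m)$ lies in degrees $\geq m$.
\end{proof}

\end{document}
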